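\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{fullpage}
\usepackage{enumerate}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1\ }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lemno}{Lemma~\ref{lem:no}}
\newtheorem*{lemprod}{Lemma~\ref{lem:product}}
\newtheorem*{lemcomp}{Lemma~\ref{lem:compose}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Testing Decision Trees with Polynomial Slack}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

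\begin{abstract}
Deciding whether a boolean function has a small decision tree can be much
cheaper than finding the tree, if one is content with a rough answer. Blanc,
Lange, and Tan gave a tester whose query complexity is polylogarithmic in $s$
and which distinguishes decision trees of size $s$ from functions far from every
tree of size $s^{O(\log^2 s)}$, under the uniform distribution. They asked how
far this quasi-polynomial slack can be reduced.

We show that at this query complexity the slack cannot be made polynomial. For
every constant $C\ge2$, distinguishing trees of size $s$ from functions that are
$0.49$-far from every tree of size $s^C$ requires $2^{(\log s)^{c/\log C}}$
queries, where $c>0$ is an absolute constant. The bound applies to adaptive
testers with two-sided error, classical or quantum, and to functions of only
$O(\log s)$ variables. It remains superpolynomial in $\log s$ for exponents $C$
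as large as $(\log s)^{\Omega(1/\log\log\log s)}$. To our knowledge, the best
earlier lower bound for two-sided testers was $\Omega(\log s)$, even with no
slack.

As consequences, we obtain lower bounds for reconstructing decision trees, for
every top-down splitting rule that makes few queries, and for approximating the
query complexity of a black-box function. The proof combines a secret-sharing
game, quadratic forms over $\F$, and proofs of proximity.
\end{abstract}

\section{Introduction}

Decision trees are useful largely because small ones are easy to read. A tree
with a few dozen leaves that predicts whether a loan will be repaid can be
audited by hand, while an equally accurate tree with a million leaves cannot.
Before trying to replace a black-box classifier $f$ by a tree, one would
therefore like to know roughly how large the tree has to be. This is a problem
in property testing~\cite{RS96,GGR98}: using few queries to $f$, distinguish the
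case that $f$ is a decision tree with $s$ leaves from the case that it is far
from all such trees.

The known testers for this problem make $\tilde O(s)$ queries at
best~\cite{DLM07,CGM11,Bsh20}, about one for each leaf. For the purpose just
described, however, the exact size hardly matters. It is natural to follow
Kearns and Ron~\cite{KR00} and give the tester some \emph{slack}, requiring it
to reject only functions that are far from all trees of some larger size $S$.
Blanc, Lange, and Tan~\cite{BLT22} showed that slack can bring an exponential
saving. For a constant distance parameter, their tester makes
$\poly(\log s)\cdot\log n$ queries to a function of $n$ variables, with
$S=s^{O(\log^2s)}$. They posed the problem of narrowing the gap between this
quasi-polynomial and $s$, and also pointed to the gap between the $\tilde O(s)$
upper bound and the $\Omega(\log s)$ lower bound for testing with no slack.

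There is some reason to hope for a tester with polylogarithmic query complexity
and $S=\poly(s)$. Such a tester only has to approximate the depth of the best
tree within a constant factor. That depth is about $\log s$, and it can be
measured by following a few random paths, provided that one can choose a good
variable to query at each node along the way. The question is thus closely tied
to whether good splits can be recognized from a small number of queries.

In this work, we show that they cannot, and that no such tester exists. We
construct two distributions over functions that look exactly the same to any
algorithm making $2^{(\log s)^{o(1)}}$ queries. Functions from the first are
trees of depth $\log s$. Functions from the second are, with high probability,
almost uncorrelated with every tree of size $s^C$.

\subsection{Our Results}

Our main result is a trade-off between the slack of a tester and its query
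complexity. We describe it first, followed by its consequences and the ideas in
its proof.

\myparagraph{Testing with slack.}
For an absolute constant $c>0$ and every exponent $C$ between $2$ and
$(\log s)^{c/\log\log\log s}$, we show that distinguishing size $s$ from far
from size $s^C$ takes $2^{(\log s)^{c/\log C}}$ queries
(Theorem~\ref{thm:main}). This holds even at distance $\frac12-o(1)$. Together
with the tester of~\cite{BLT22}, it places the best exponent achievable with
$\poly(\log s)\cdot\log n$ queries between
\[
(\log s)^{\Omega(1/\log\log\log s)}\qquad\mbox{and}\qquad O(\log^2 s).
\]

\myparagraph{Reconstruction and top-down induction.}
The usual way to build a tree is to grow it from the root, choosing each split
by estimating a statistic such as impurity, influence, or noise sensitivity. We
show that every rule of this kind that makes $2^{(\log s)^{o(1)}}$ queries per
node fails to reach error $0.49$ at polynomial size on some target of size $s$.
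The same bound holds for reconstruction algorithms in the sense
of~\cite{BLT22}. See Section~\ref{sec:local}.

\myparagraph{Estimating query complexity.}
Our hard functions have depth proportional to their number of variables $n$. It
follows that approximating the deterministic or randomized query complexity of a
black-box function within any constant factor takes $2^{n^{\Omega(1)}}$ queries,
even if the approximation is only required to hold for some nearby function. See
Section~\ref{sec:qc}.

\myparagraph{Techniques.}
A decision tree must choose its early queries before it sees the later answers.
We make this the only difference between our two distributions. We begin with a
game of $4k$ rounds whose winning condition is given by a large random table. In
one case the player has a perfect strategy. In the other, winning moves always
exist in hindsight, but a player who must announce them as the game unfolds is
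wrong in a constant fraction of the rounds. Telling the cases apart requires
$2^k$ entries of the table.

We then turn the game into a function of $\poly(k)$ variables. A tree makes a
move by choosing which variable of a small gadget to leave unread, and it learns
the next challenge only by evaluating many gadgets. A quadratic form built from
a proof of proximity charges the tree extra queries for wrong moves. This gives
a gap of $1+\Omega(1)$ in depth, which we amplify by composition.

\subsection{Related Work}

{\bf Testing decision trees.}
Kearns and Ron~\cite{KR00} studied testing with slack for trees over $[0,1]^n$
with $n$ constant. Over the hypercube, Diakonikolas et al.~\cite{DLM07} gave a
tester with no slack and $\poly(s/\eps)$ queries, which was improved by
Chakraborty, Garc\'ia-Soriano, and Matsliah~\cite{CGM11} and by
Bshouty~\cite{Bsh20} to $\tilde O(s/\eps)$. Bshouty and Haddad~\cite{BH26} treat
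very small $\eps$. Bshouty and Haddad-Zaknoon~\cite{BH21} gave a polynomial-time
tester with $\poly(s/\eps)$ queries and $S=(s/\eps)^{O(\log(s/\eps))}$. The
$\Omega(\log s)$ lower bound is due to Blais, Brody, and Matulef~\cite{BBM12},
improving on~\cite{DLM07}. Stronger bounds are known for one-sided
testers~\cite{BBM12} and for distribution-free testers that see only random
examples~\cite{BFH21}. These do not apply to the model considered here.

\myparagraph{Hardness of minimizing decision trees.}
Independent sets and vertex covers have been used to prove computational
hardness for decision trees by Zantema and Bodlaender~\cite{ZB00} and by Koch,
Strassle, and Tan~\cite{KST23}. Sieling~\cite{Sie08} and Koch et
al.~\cite{KST24} amplify small gaps by product constructions. We borrow this
general plan. Those results concern exact representation or specially chosen
input distributions, whereas we need an unconditional bound on queries under the
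uniform distribution, and our encoding is different.

\myparagraph{Tools.}
We use proofs of proximity~\cite{BGHSV06,DR06} as a black box and convert them
to graphs in the manner of Feige et al.~\cite{FGLSS96}. Our direct product lemma
is a martingale argument in the spirit of Drucker~\cite{Dru12}, and our
composition lemma uses the simulation of Anshu et al.~\cite{AGJ17}. We prove
both lemmas in full, since we cannot afford to lose a constant factor in depth.

\section{The Model of Testing with Slack}
\label{sec:model}

The \emph{size} of a decision tree is its number of leaves, and $\DT_s$ is the
class of functions $f:\{0,1\}^n\to\{0,1\}$ computed by trees of size at most
$s$. We assume that no path queries a variable twice. Inputs are uniformly
distributed, and $\dist(f,\DT_s)=\min_{g\in\DT_s}\Pr_x[f(x)\ne g(x)]$. We
identify $\{0,1\}$ with $\F$ and take logarithms to base $2$.

\begin{definition}[Tester with slack]
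An \emph{$(s,S,\eps)$-tester} is a randomized or quantum algorithm with adaptive
query access to $f$ that
\begin{enumerate}
\setlength{\itemsep}{1pt}
\item accepts with probability at least $\frac23$ if $f\in\DT_s$, and
\item rejects with probability at least $\frac23$ if $\dist(f,\DT_S)\ge\eps$.
\end{enumerate}
\end{definition}

The task becomes easier as $S$ and $\eps$ grow. The following bound therefore
holds for all smaller values of these parameters as well, including $S=s$ and
every constant $\eps<\frac12$.

\begin{theorem}
\label{thm:main}
There are constants $c,c_1>0$ such that the following holds for all sufficiently
large $s$. Let $2\le C\le(\log s)^{c/\log\log\log s}$ and $n\ge C^{c_1}\log s$.
Every $(s,\,s^C,\,\frac12-\frac1{\log s})$-tester for functions of $n$ variables
makes at least
\[
2^{(\log s)^{c/\log C}}
\]
queries. This holds even if the tester is only required to accept trees of depth
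at most $\log s$.
\end{theorem}

For $C=(\log s)^{c/(2\log\log\log s)}$ and $n=\lceil\log^2s\rceil$, the bound is
$(\log s)^{\log\log s}$. This gives the following.

\begin{corollary}
For $C=(\log s)^{c/(2\log\log\log s)}$, there is no $(s,s^C,0.49)$-tester with
query complexity $\poly(n,\log s)$.
\end{corollary}

We use two measures of average-case difficulty. For a function $g$ with any
finite range, $\Delta(g)$ is the least expected number of queries, on a uniform
input, of a tree that computes $g$ exactly. A boolean function $f$ is
\emph{$(d,\eta)$-hard} if $|\E_x(-1)^{f(x)+T(x)}|\le\eta$ for every tree $T$ of
depth at most $d$.

\section{Hiding the Value of a Game}
\label{sec:game}

Fix an integer $k\ge2$ and let $H=4k$. Our game has $H$ rounds. In round $j$ the
player sends a \emph{message} $a_j\in\F^k$ and then receives a \emph{challenge}
$y_j\in\F^H$. The coordinates of both are numbered from $0$. A \emph{strategy}
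$\alpha$ specifies a message $\alpha_j(y_{<j})$ for each round $j$ and each
sequence of earlier challenges. We write $\alpha(y)$ for the whole sequence of
messages that it sends against $y=(y_1,\ldots,y_H)$.

Given messages $a$, challenges $y$, and a secret bit $\sigma$, define an array
$z$ over $\F$ with rows $0,\ldots,H$ and columns $0,\ldots,k$. Its entry
$z_{0,k}$ is $\sigma$, and all other entries of row $0$ and of column $k$ are
zero. The remaining entries are
\begin{equation}
\label{eq:array}
z_{j,\kappa}=a_{j,\kappa}+\sum_{i=0}^{j-1}y_{j,i}\,z_{i,\kappa+1}
\qquad(1\le j\le H,\ \ 0\le\kappa<k).
\end{equation}
Thus each column receives a masked hash of the column to its right. Row $j$
depends only on $\sigma$, $a_{\le j}$, and $y_{\le j}$. Let
$\Phi_\sigma(y,a)=(z_{1,0},\ldots,z_{H,0})$. For fixed $y$, this is a linear
function of $(\sigma,a)$.

\begin{definition}
A \emph{table} $B$ has an entry $B(y)\in\F^H$ for every challenge sequence $y$.
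The messages $a$ are \emph{valid} for $y$ if $\Phi_0(y,a)=B(y)$. For a bit
$\sigma$ and a strategy $\alpha$, the table $B_{\sigma,\alpha}$ is defined by
$B_{\sigma,\alpha}(y)=\Phi_\sigma(y,\alpha(y))$.
\end{definition}

Valid messages exist for every $B$ and $y$, because flipping $a_{j,0}$ flips
$z_{j,0}$ and no other entry. For $B_{0,\alpha}$, the strategy $\alpha$ always
produces valid messages. To study the case $\sigma=1$, we track how far to the
left the secret has spread. Define the \emph{level} after round $j$ to be
\[
h_j=\min\{\kappa: z_{i,\kappa}=1\mbox{ for some }i\le j\},
\]
so that $k=h_0\ge h_1\ge\cdots\ge h_H\ge0$. We first show that the secret is
well hidden.

\begin{lemma}
\label{lem:hide}
Let $\alpha$ be a uniformly random strategy and let $Y$ be a set of fewer than
$2^k$ challenge sequences. The distribution of $(B_{\sigma,\alpha}(y))_{y\in Y}$
is the same for $\sigma=0$ and $\sigma=1$.
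\end{lemma}

\begin{proof}
It suffices to find a strategy $\beta$ with $\Phi_1(y,\beta(y))=0$ for all
$y\in Y$. By linearity $B_{1,\alpha+\beta}$ then agrees with $B_{0,\alpha}$ on
$Y$, and $\alpha+\beta$ is again uniform.

We define $\beta$ round by round, with $\sigma=1$. A prefix $y_{<j}$ determines
rows $0,\ldots,j-1$ of the array. Let $y^*$ be a most frequent $j$th challenge
among the members of $Y$ with this prefix (arbitrary if there are none), and set
$\beta_j(y_{<j})_\kappa=\sum_{i<j}y^*_iz_{i,\kappa+1}$. Then
\[
z_{j,\kappa}=\sum_{i<j}(y_{j,i}+y^*_i)\,z_{i,\kappa+1}.
\]
Now follow any $y\in Y$. If $y_j=y^*$, then row $j$ is zero and $h_j=h_{j-1}$.
Otherwise $h_j\ge h_{j-1}-1$, and the number of members of $Y$ that agree with
$y$ so far drops by at least half. The second case occurs at most $\log|Y|<k$
times. Hence $h_H\ge1$, and column $0$ is zero.
\end{proof}

Against random challenges, on the other hand, the level tends to fall. We need a
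form of this statement that applies to a player who may revise all earlier
messages in every round. Fix $\alpha$. A \emph{guess for round $j$} is a
sequence $\hat a=(\hat a_1,\ldots,\hat a_j)$ of messages. Given $y$, form rows
$0,\ldots,j$ of the array with $\sigma=1$ and messages
$\hat a_i+\alpha_i(y_{<i})$. The guess is \emph{exposed} if this array has
$h_{j-1}=0$ or $h_j<h_{j-1}$.

\begin{lemma}
\label{lem:expose}
Fix a strategy $\alpha$.
\begin{enumerate}[(a)]
\setlength{\itemsep}{1pt}
\item For every guess for round $j$ and every $y_{<j}$, there are a nonzero
linear map $\psi:\F^H\to\F$ and a bit $\tau$ such that the guess is exposed
whenever $\psi(y_j)=\tau$.
\item If $a$ is valid for $y$ with respect to $B_{1,\alpha}$, then the guess
$a_{\le j}$ is exposed for at most $k$ values of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), the guess and $y_{<j}$ determine rows $0,\ldots,j-1$, and hence
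$h=h_{j-1}$. If $h=0$, any $\psi$ and $\tau$ will do. Otherwise
$\psi(y_j)=\sum_{i<j}y_{j,i}z_{i,h}$ is a nonzero map. By~\eqref{eq:array},
$z_{j,h-1}$ equals $\psi(y_j)$ plus a bit that does not depend on $y_j$. Choose
$\tau$ to make this entry $1$.

For (b), validity and linearity give $\Phi_1(y,a+\alpha(y))=0$. The levels of
this single array are therefore all positive, and they can decrease fewer than
$k$ times.
\end{proof}

\section{Encoding the Game in a Function}
\label{sec:encode}

We now show that a decision tree can be made to play the game. It is convenient
to allow a non-boolean output at this stage.

\begin{theorem}
\label{thm:base}
There are constants $\gamma,c_2>0$ such that for every $k\ge2$ there are
integers $n_0\in[k,k^{c_2}]$ and $A\in[n_0/2,n_0]$, a finite set $\Sigma$, and a
function $g_B:\{0,1\}^{n_0}\to\Sigma$ for each table $B$, with the following
properties.
\begin{enumerate}[(i)]
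\setlength{\itemsep}{1pt}
\item For each $x$, the value $g_B(x)$ depends on a single entry of $B$.
\item On every subcube, $g_B$ is either constant or takes each value with
probability at most $\frac34$.
\item If $B=B_{0,\alpha}$ for some $\alpha$, then $g_B$ has a tree of depth $A$.
\item If $B=B_{1,\alpha}$ for some $\alpha$, then $\Delta(g_B)\ge(1+3\gamma)A$.
\end{enumerate}
\end{theorem}

The construction rests on a family of quadratic forms whose decision trees
correspond to independent sets.

\begin{definition}
Let $\Gamma$ be a simple graph. Give each vertex $v$ two variables $x_{v,0}$ and
$x_{v,1}$, and write $\pi_v=x_{v,0}+x_{v,1}$ and $\lambda_v=\sum_{u\sim v}\pi_u$.
The \emph{form of $\Gamma$} is the polynomial over $\F$
\[
Q_\Gamma(x)=\sum_vx_{v,0}+\sum_{\{u,v\}\in E(\Gamma)}\pi_u\pi_v.
\]
\end{definition}

\begin{lemma}
\label{lem:form}
Let $\Gamma$ be a simple graph.
\begin{enumerate}[(a)]
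\setlength{\itemsep}{1pt}
\item If $I$ is an independent set, then $Q_\Gamma$ can be evaluated by reading
both variables of each vertex outside $I$, and then only $x_{v,\lambda_v}$ for
each $v\in I$.
\item If $Q_\Gamma$ is constant on a subcube containing $x$, then the subcube
fixes the variable $x_{v,\lambda_v(x)}$ of every vertex $v$. The vertices whose
other variable is free form an independent set.
\end{enumerate}
\end{lemma}

\begin{proof}
The terms involving $v$ add up to $x_{v,0}+\lambda_v\pi_v=x_{v,\lambda_v}$. No
term involves two vertices of an independent set, which gives (a). The same
identity shows that flipping $x_{v,\lambda_v(x)}$ at $x$ flips $Q_\Gamma$, which
gives the first claim of (b). If two adjacent vertices each had one free
variable, the product of these variables would have coefficient $1$ in the
restricted polynomial, which would then not be constant.
\end{proof}

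\myparagraph{Making moves.}
A \emph{gadget} is a copy of the form of a single edge, whose two vertices we
call sides $0$ and $1$.\footnote{Up to renaming and negation, this is the
four-bit function of Ambainis~\cite{Amb06}.} By Lemma~\ref{lem:form}(a), for
either bit $b$ a gadget can be evaluated with three queries, leaving one
variable of side $b$ unread. We call this \emph{committing to $b$}. Afterwards
the parity $\pi_{1-b}$ is known, and learning $\pi_b$ would cost one more query.

In each round the tree will commit to an encoding of all its messages so far.
Let $m=256kH$, and fix a linear map $\Enc:\F^{kH}\to\F^m$ that sends every
nonzero vector to a word of weight at least $m/4$. A random linear map fails to
do so with probability at most $2^{kH}e^{-m/8}<1$. We pad shorter inputs with
zeros and write
\[
W(a)=\big(\Enc(a_{\le1}),\ldots,\Enc(a_{\le H})\big)\in\F^{H\times m}.
\]
To check these commitments we use the following standard form of the existence
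of proofs of proximity.

\begin{lemma}[Ben-Sasson et al.~\cite{BGHSV06}, Dinur and Reingold~\cite{DR06}]
\label{lem:pcpp}
For every $\delta>0$ there is an integer $p\ge1$ with the following property.
For every boolean circuit of size $L\ge2$ (counting its inputs) there is a list
of constraints, each on at most $p$ boolean variables taken from the input $w$
and a set of auxiliary variables. The length of the list is a power of two and
at most $L^p$. If the circuit accepts $w$, then some setting of the auxiliary
variables satisfies every constraint. If $w$ differs from every accepted input
in more than a $\delta$ fraction of its coordinates, then every setting violates
at least half of the constraints.
\end{lemma}

Fix $\delta=10^{-4}$. For each $y$ and each possible value of $B(y)$, the set
$\{W(a):a\mbox{ is valid for }y\}$ is a nonempty affine subspace, so it is
recognized by a circuit of size $\poly(k)$. Fix a list of constraints for each
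of these circuits. By repeating the lists, we may assume that they all have the
same length $R$, a power of two with $8H\le R\le\poly(k)$.

\myparagraph{Generating challenges.}
A \emph{position} is a triple $e=(j,r,i)\in[H]\times[R]\times[m]$, and $M=HRm$
is the number of positions. The $m$ positions with the same $(j,r)$ form a
\emph{block} of round $j$. Each position has its own gadget, with output $o_e$.
Fix a matrix $P\in\F^{H\times R}$ such that every nonempty sum of rows has
weight more than $R/4$. A random matrix fails with probability at most
$2^He^{-R/8}<1$. The challenges are
\[
y_j=P\,(o_{j,1},\ldots,o_{j,R})^{\top},\qquad\mbox{where}\quad
o_{j,r}=\sum_{i=1}^mo_{(j,r,i)}.
\]
As in the resilient functions of Chor et al.~\cite{CGH85}, this ensures that
every nonzero linear function of $y_j$ involves many blocks.

\myparagraph{Checking moves.}
Given $y$ and $B(y)$, we build a graph $\Gamma$ in which some vertices are
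labeled by partial assignments to $w$ and the auxiliary variables.
\begin{enumerate}
\setlength{\itemsep}{1pt}
\item Each position $e=(j,r,i)$ has a six-cycle $v_0v_1\cdots v_5$. We call
$\{v_0,v_2,v_4\}$ its class $0$ and $\{v_1,v_3,v_5\}$ its class $1$. The vertex
$v_2$ is labeled ``$w_{j,i}=0$'' and $v_1$ is labeled ``$w_{j,i}=1$''. The other
four are unlabeled. We call $v_0$ and $v_3$ the \emph{ports} of classes $0$ and
$1$.
\item Each of the $R$ constraints has $Hm$ cliques of size $2^p$, for a total of
$M$ cliques. The vertices of a clique are labeled by the satisfying assignments
of its constraint, each used at least once. (There is such an assignment,
because the circuit accepts some input.)
\item Any two vertices with contradictory labels are adjacent.
\end{enumerate}
The vertex set does not depend on $y$ or $B$, and neither do the two neighbors
of any port.

We call the variables of $Q_\Gamma$ \emph{check variables}. If $v$ is the port
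of class $b$ at position $e$, then $x_{v,1}$ is defined to be the parity $\pi_b$
of gadget $e$. All other check variables are new input variables. The number of
input variables is thus
\[
n_0=4M+10M+2^{p+1}M,
\]
coming from the gadgets, cycles, and cliques. We set $A=n_0-4M$ and
\[
g_B(x)=\big((o_e)_e,\ Q_\Gamma\big)\in\Sigma=\{0,1\}^{M+1},
\]
where $\Gamma$ is the graph for the challenges $y$ generated by $x$.

Property (i) is immediate. For (ii), recall that a nonconstant function of
degree at most two over $\F$ takes each value with probability at most
$\frac34$. Each $o_e$ has degree two. On a subcube where all of them are
constant, $\Gamma$ is fixed, and the last output has degree at most two as well.
Property (iii) is the next statement.

\begin{proposition}
If $B=B_{0,\alpha}$, then $g_B$ has a tree of depth $n_0-4M$.
\end{proposition}

\begin{proof}
Consider the following tree.
\begin{quote}
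{\sc Strategy Tree}( $\alpha$ )
\begin{enumerate}
\setlength{\itemsep}{1pt}
\item For $j=1,\ldots,H$: set $a_j=\alpha_j(y_{<j})$, commit each gadget
$(j,r,i)$ to the bit $w_{j,i}=\Enc(a_{\le j})_i$, and compute $y_j$.
\item Extend $w=W(a)$ to an assignment that satisfies all constraints.
\item Let $I$ consist of class $w_{j,i}$ of each cycle $(j,r,i)$ and one vertex
of each clique whose label agrees with this assignment.
\item Evaluate $Q_\Gamma$ using $I$, as in Lemma~\ref{lem:form}(a).
\end{enumerate}
\end{quote}
Step 2 is possible because $a=\alpha(y)$ is valid. The set $I$ is independent
and has size $4M$. After Step 1, the unread input variables are in one-to-one
correspondence with the unknown check variables, and each of the latter can be
learned with one query. The check variables that are already known all belong to
ports outside $I$. Step 4 therefore leaves one input variable unread for each
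vertex of $I$.
\end{proof}

The main step is to show that when $\sigma=1$, no tree comes close to this cost,
whatever the order of its queries.

\begin{lemma}
\label{lem:no}
If $B=B_{1,\alpha}$, then $\Delta(g_B)\ge n_0-4M+\delta M$.
\end{lemma}

\begin{proof}[Proof outline]
By Lemma~\ref{lem:form}(b), the unread variables at a leaf define an independent
set. If its size is close to $4M$, then its cycles nearly spell out $W(a)$ for
some valid $a$. At about a quarter of the positions, the cycle can only take the
class to which the gadget was committed.

On the other hand, while the tree has worked through at most $R/4$ blocks of
round $j$, it cannot predict any linear function of $y_j$. We decode each of
these first blocks to a guess. By Lemma~\ref{lem:expose}, about half of the
guesses are exposed in expectation, and at most a quarter are both exposed and
correct. A typical wrong guess accounts for $\Omega(m)$ commitments that
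disagree with $W(a)$. The full proof is in Appendix~\ref{app:encode}.
\end{proof}

Taking $\gamma=\delta/(3(14+2^{p+1}))$ gives property (iv) and completes the
proof of Theorem~\ref{thm:base}.

\section{Amplifying the Gap}
\label{sec:amplify}

Theorem~\ref{thm:base} gives a small gap, for exact computation of a non-boolean
function. We first convert it to a gap for approximating a boolean function, and
then enlarge it by composition.

\subsection{Products and Composition}

For an integer $N$ and a map $\rho:\Sigma^N\to\{0,1\}$, define
\[
G_{B,\rho}(x^1,\ldots,x^N)=\rho\big(g_B(x^1),\ldots,g_B(x^N)\big).
\]
If $B=B_{0,\alpha}$, this function has a tree of depth $NA$ for every $\rho$.

\begin{lemma}
\label{lem:product}
Let $k$ be sufficiently large, $N\ge n_0^3$, and $B=B_{1,\alpha}$. With
probability at least $0.99$ over a uniformly random $\rho$, the function
$G_{B,\rho}$ is $((1+\gamma)NA,\,2^{-k})$-hard.
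\end{lemma}

\begin{proof}
See Appendix~\ref{app:amplify}.
\end{proof}

We write $F\circ G$ for the function obtained by replacing each variable of $F$
with a copy of $G$ on its own set of variables.

\begin{lemma}
\label{lem:compose}
If $F$ has $t$ variables and is $(d_1,\eta_1)$-hard, and $G$ is
$(d_2,\eta_2)$-hard, then $F\circ G$ is $(d_1d_2,\,\eta_1+t\eta_2)$-hard.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:amplify}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

{\bf Parameters:}
Write $D=\log s$, and let $\ell$ be the least integer with
$(1+\gamma)^\ell\ge4C$. Then $\ell\le c_1\log C$ for an absolute constant $c_1$.
Set $c=1/(8c_1c_2)$ and $K=D^{c/\log C}$. Our goal is a lower bound of $2^K$.
The upper bound on $C$ gives $K\ge\log D$, so $K$ is large when $s$ is. Apply
Theorem~\ref{thm:base} with
\[
k=\big\lfloor D^{1/(4c_2\ell)}\big\rfloor\ge\lfloor K^2\rfloor\ge4K.
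\]
We have $n_0^4\le D^{1/\ell}$, which also shows that $\ell\le\log D$. Put
\[
N=\lfloor D^{1/\ell}/A\rfloor,\qquad d=NA,\qquad u=Nn_0\le2d.
\]
Then $N\ge n_0^3\ge k\ge2\ell$ and
$D^{1/\ell}\ge d\ge(1-\frac1{N+1})D^{1/\ell}$. Hence
\[
D/2\le d^\ell\le D\qquad\mbox{and}\qquad
u^\ell\le2^\ell D\le\min\{D^2,\,C^{c_1}D\}.
\]
For $\sigma\in\{0,1\}$, draw $\alpha$ and $\rho$ uniformly and independently,
and let $f_\sigma=G\circ\cdots\circ G$ be the $\ell$-fold composition of
$G=G_{B_{\sigma,\alpha},\rho}$. It has $u^\ell\le n$ variables. We add dummy
variables to reach $n$. This does not change the distance to $\DT_{s^C}$, since
the dummy variables of an approximating tree can be fixed to their best values.

\medskip\noindent{\bf The gap:}
The function $f_0$ always has a tree of depth $d^\ell\le\log s$. By
Lemma~\ref{lem:product} and $\ell-1$ applications of Lemma~\ref{lem:compose},
with probability at least $0.99$ the function $f_1$ is hard with parameters
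\[
(1+\gamma)^\ell d^\ell\ge2CD\qquad\mbox{and}\qquad
(1+u+\cdots+u^{\ell-1})2^{-k}\le D^22^{-4K}\le D^{-2}.
\]
Cutting a tree of size $s^C$ at depth $\lfloor2CD\rfloor$ changes it on at most
an $s^C2^{-2CD}\le1/s$ fraction of the inputs. So in this event
\[
\dist(f_1,\DT_{s^C})\ge\frac12-\frac1{2D^2}-\frac1s\ge\frac12-\frac1{\log s}.
\]
A tester must therefore accept $f_0$ with probability at least $\frac23$, and
$f_1$ with probability at most $\frac13+0.01$.

\medskip\noindent{\bf Indistinguishability:}
Suppose that the tester makes $q<2^K$ queries. Its acceptance probability is a
polynomial of degree at most $2q$ in the values of the tested function, in both
the classical and the quantum case~\cite{BBCMW01}. Fix $\rho$. By property (i),
one value of $f_\sigma$ can be computed by adaptively reading at most
$N(1+u+\cdots+u^{\ell-1})\le u^\ell\le D^2$ entries of the table. Each monomial
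of the polynomial is thus computed by an adaptive procedure, the same for both
values of $\sigma$, that reads at most $2qD^2<2^{3K+1}\le2^k$ entries. Any one
transcript of this procedure occurs exactly when a fixed set of fewer than $2^k$
entries takes given values. By Lemma~\ref{lem:hide}, its probability does not
depend on $\sigma$. The tester therefore accepts $f_0$ and $f_1$ with the same
probability, a contradiction. \qed

\subsection{Application: Reconstruction and Top-Down Induction}
\label{sec:local}

A \emph{reconstruction algorithm}~\cite{BLT22} of size $S$ is given query access
to an arbitrary $f$ and a random string. These determine a tree $T_f$ of size at
most $S$, and the algorithm computes $T_f(x)$ for any requested $x$. A
\emph{splitting rule} is given query access to $f$, a random string shared by
all nodes, and the path from the root to a node. It returns either a leaf label
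or a new variable to query at that node. It too defines a tree $T_f$, whose size
is not bounded in advance.

\begin{corollary}
Fix a constant $C\ge1$ and let $n\ge(2C)^{c_1}\log s$. Consider a reconstruction
algorithm of size $s^C$ that makes $q$ queries per request, or a splitting rule
that makes $q$ queries per node. Suppose that for every $f\in\DT_s$, with
probability at least $\frac34$, the tree $T_f$ has size at most $s^C$ and error
at most $0.49$. Then $q\ge2^{(\log s)^{\Omega(1)}}$.
\end{corollary}

\begin{proof}
Let $T'$ be $T_f$ in the first case, and $T_f$ cut at depth
$\lfloor2C\log s\rfloor$ in the second. For every $f$, the tree $T'$ has size at
most $s^{2C}$ and can be evaluated with $O(q\log s)$ queries. If $f\in\DT_s$,
then with probability at least $\frac34$ its error is at most $0.49+1/s$. If $f$
is $0.499$-far from $\DT_{s^{2C}}$, its error is always at least $0.499$.
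Estimating the error on $O(1)$ random inputs gives an $(s,s^{2C},0.499)$-tester
with $O((q+1)\log s)$ queries, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Application: Estimating Query Complexity}
\label{sec:qc}

Because our hard functions are almost uncorrelated with shallow trees, they are
also far from functions with efficient randomized query algorithms.

\begin{corollary}
Fix a constant $C\ge2$ and let $d$ be sufficiently large. For functions of
$\lceil C^{c_1}d\rceil$ variables, it takes $2^{d^{c/\log C}}$ queries to
distinguish those of deterministic query complexity at most $d$ from those that
are $0.1$-far from every function of bounded-error randomized query complexity
at most $Cd$.
\end{corollary}

\begin{proof}
If $f$ is $0.1$-close to a function of randomized query complexity at most $Cd$,
then by averaging some tree of depth at most $Cd$ has error at most
$\frac13+0.1<\frac12-\frac1d$ on $f$. Apply Theorem~\ref{thm:main} with $s=2^d$.
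\end{proof}

\section{Conclusions}

We have shown that polylogarithmically many queries do not suffice to estimate
the size of a decision tree to within a polynomial, so that superpolynomial
slack is unavoidable in the tester and the reconstruction algorithm
of~\cite{BLT22}. Two quantitative questions remain. For polylogarithmic testers,
our lower bound on the exponent $C$ is $(\log s)^{\Omega(1/\log\log\log s)}$,
and we do not know whether a fixed power of $\log s$ is necessary. For constant
$C$, the query complexity lies between $2^{(\log s)^{\Omega(1)}}$ and
$\tilde O(s)$, and we do not know whether $s^{o(1)}$ queries are enough.

\appendix

\section{Proofs for Encoding the Game}
\label{app:encode}

This appendix gives the argument outlined at the end of
Section~\ref{sec:encode}.

\begin{lemno}[Restated]
If $B=B_{1,\alpha}$, then $\Delta(g_B)\ge n_0-4M+\delta M$.
\end{lemno}

\begin{proof}
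Let $T$ compute $g_B$ exactly and let $x$ be uniform. Write the depth of the
leaf reached by $x$ as $n_0-4M+X$. We must show that $\E X\ge\delta M$. We will
define a count $Z$ of mismatched positions, show that $Z\le2X+\delta M$ on every
input, and then show that $\E Z\ge3\delta M$.

\myparagraph{Decoding a leaf.}
On the subcube of the leaf all gadget outputs are constant, so $y$ and $\Gamma$
are fixed. By Lemma~\ref{lem:form}(b), each gadget has at most one free
variable. If it lies on side $b$, then it flips $\pi_b$ and no other check
variable. The leaf therefore corresponds to a subcube of the check variables, of
the same dimension, on which $Q_\Gamma$ is constant. By
Lemma~\ref{lem:form}(b) again, the vertices with a free check variable have
exactly one each and form an independent set $I$. Thus $X=4M-|I|$.

The set $I$ has at most one vertex in each clique and at most three in each
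cycle. Call a cycle \emph{full} if it has three, in which case they form one of
its two classes. The labels of the vertices in $I$ are consistent, so we can
extend them to an assignment to $w$ and the auxiliary variables. A full cycle at
$(j,r,i)$ then has class $w_{j,i}$, and a clique whose constraint is violated
does not meet $I$. Hence
\begin{equation}
\label{eq:deficit}
X\ge\#\{\mbox{cycles that are not full}\}+
\#\{\mbox{cliques of violated constraints}\}.
\end{equation}
Among the message sequences valid for $y$, let $a$ be one for which $W(a)$ is
closest to $w$. Call the position $(j,r,i)$ \emph{mismatched} unless its cycle
is full and has class $W(a)_{j,i}$, and let $Z$ be the number of mismatched
positions. If $w$ and $W(a)$ differ in at most $\delta Hm$ coordinates, then
\eqref{eq:deficit} gives $Z\le X+\delta M$. Otherwise Lemma~\ref{lem:pcpp}
and~\eqref{eq:deficit} give $X\ge M/2\ge Z/2$. In both cases,
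\begin{equation}
\label{eq:Z}
Z\le2X+\delta M.
\end{equation}

\myparagraph{Binding positions.}
At a node of $T$, a gadget is \emph{closed} if the variables read so far
determine its output, and \emph{open} otherwise. At the moment a gadget closes,
at most one of its variables is unread. Define its \emph{commitment} to be the
side of that variable, or $0$ if there is none.

Call a position \emph{binding} if $\lambda_v(x)=0$ for both of its ports $v$.
These two conditions read $\pi_{v_1}=\pi_{v_5}$ and $\pi_{v_2}=\pi_{v_4}$. They
involve no gadget variables, and the positions are binding independently with
probability $\frac14$. We claim that
\begin{equation}
\label{eq:bind}
\mbox{a binding position $(j,r,i)$ whose commitment differs from $W(a)_{j,i}$ is
mismatched.}
\end{equation}
Indeed, suppose that the position is binding and not mismatched, and let
$b=W(a)_{j,i}$. The port $v$ of class $b$ lies in $I$. Since $\lambda_v(x)=0$,
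the leaf fixes $x_{v,0}$, so the free check variable of $v$ is
$x_{v,1}=\pi_b$. Some variable on side $b$ of the gadget is therefore never
read, and the commitment is $b$.

Call a block \emph{regular} if the support of every nonzero codeword of $\Enc$
contains at least $m/32$ of the block's binding positions. For one codeword the
expected number is at least $m/16$. By the Chernoff bound and a union bound, a
block is irregular with probability at most $2^{kH}e^{-m/128}\le0.01$.

\myparagraph{Extracting guesses.}
A block is \emph{settled} once at most $m/64$ of its gadgets are open. No block
is settled at the root, all are settled at every leaf, and each query settles at
most one. For $j\in[H]$ and $1\le t\le R/4$, consider the node on the path of
$x$ at which the number of settled blocks of round $j$ reaches $t$, and the
block that has just settled. Let $\hat a^{j,t}$ be the guess for round $j$ whose
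encoding disagrees with the fewest commitments among the positions of this block
that are binding and are closed at this node. Ties are broken lexicographically.

We show that $\hat a^{j,t}$ is exposed with probability at least $0.49$.
Condition on the node and on all input variables outside the gadgets of round
$j$. This fixes the binding positions, the guess $\hat a^{j,t}$, and $y_{<j}$,
and so it fixes the pair $(\psi,\tau)$ of Lemma~\ref{lem:expose}(a). The unread
variables in the gadgets of round $j$ remain uniform and independent. By the
choice of $P$, the bit $\psi(y_j)$ is the sum of all gadget outputs in some set
of more than $R/4$ blocks. Only $t\le R/4$ blocks of round $j$ are settled, so
this sum includes more than $m/64$ open gadgets. The outputs of different
gadgets are independent, and an open gadget has $|\E(-1)^{o_e}|\le\frac12$
because its output is nonconstant and of degree at most two. Thus
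$|\E(-1)^{\psi(y_j)}|\le2^{-m/64}$, and $\psi(y_j)=\tau$ with probability at
least $0.49$.

\myparagraph{Counting mismatches.}
Call the pair $(j,t)$ \emph{wrong} if $\hat a^{j,t}\ne a_{\le j}$. On every
input and for every $t$, Lemma~\ref{lem:expose}(b) shows that all but at most
$k$ of the exposed guesses $\hat a^{j,t}$ belong to wrong pairs. Since $H=4k$,
the expected number of wrong pairs is at least
\[
\frac R4\,(0.49H-k)=0.06RH.
\]
Different pairs have different blocks, and the expected number of irregular
blocks is at most $0.01RH$. So in expectation at least $0.05RH$ wrong pairs have
a regular block.

Consider such a pair. The codewords $\Enc(\hat a^{j,t})$ and $\Enc(a_{\le j})$
differ on at least $m/32$ binding positions of the block, of which at least
$m/64$ were closed when it settled. At each of these the commitment agrees with
exactly one of the two codewords. By the choice of $\hat a^{j,t}$, it disagrees
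with $\Enc(a_{\le j})$ on at least half of the closed binding positions where
the two differ. By~\eqref{eq:bind}, the block has at least $m/128$ mismatched
positions. Hence
\[
\E Z\ge0.05RH\cdot\frac m{128}=\frac M{2560}\ge3\delta M,
\]
and~\eqref{eq:Z} gives $\E X\ge\delta M$.
\end{proof}

\section{Proofs for Amplifying the Gap}
\label{app:amplify}

\subsection{Products (proof of Lemma~\ref{lem:product})}

\begin{lemprod}[Restated]
Let $k$ be sufficiently large, $N\ge n_0^3$, and $B=B_{1,\alpha}$. With
probability at least $0.99$ over a uniformly random $\rho$, the function
$G_{B,\rho}$ is $((1+\gamma)NA,\,2^{-k})$-hard.
\end{lemprod}

\begin{proof}
Write $d=NA$, so that $d\ge Nn_0/2$. Call a subcube of $\{0,1\}^{Nn_0}$
\emph{unresolved} if at least $\gamma N/2$ of the $N$ copies of $g_B$ are
nonconstant on it. We show that a shallow tree almost always ends in an
unresolved subcube, and that a random $\rho$ makes $G_{B,\rho}$ nearly unbiased
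on all such subcubes.

Let $T$ have depth at most $(1+\gamma)d$. At a node of $T$, let $V_i\in[0,n_0]$
be the value of $\Delta$ for the $i$th copy of $g_B$, restricted by the answers
so far. Consider the depth of the current node plus $\sum_iV_i$, as $T$ runs on
a uniform input. A query to copy $i$ reduces $V_i$ by at most $1$ in
expectation, since making this query and then continuing optimally is one way to
evaluate that copy. The quantity is therefore a submartingale. It starts at
$N\Delta(g_B)\ge(1+3\gamma)d$, takes at most $Nn_0$ steps, and changes by at
most $2n_0$ in each. By Azuma's inequality, its final value is at least
$(1+2\gamma)d$ except with probability
\[
\exp\left(-\frac{\gamma^2d^2}{8Nn_0^3}\right)\le
\exp\left(-\frac{\gamma^2N}{32n_0}\right).
\]
When it is, the leaf has $\sum_iV_i\ge\gamma d$. At least
$\gamma d/n_0\ge\gamma N/2$ copies are then nonconstant, and the leaf is
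unresolved.

On an unresolved subcube the copies are independent. By property (ii), the tuple
of their outputs takes each value with probability at most
$\theta=(3/4)^{\gamma N/2}$. The mean of $(-1)^{G_{B,\rho}}$ on the subcube is a
weighted sum of the independent signs $(-1)^{\rho(\cdot)}$, and the squares of
the weights sum to at most $\theta$. By Hoeffding's inequality, this mean
exceeds $\theta^{1/4}$ in absolute value with probability at most
$2\exp(-\theta^{-1/2}/2)$. There are only $3^{Nn_0}\le3^{N^2}$ subcubes, so for
large $k$, with probability at least $0.99$ this happens for no unresolved
subcube. For such a $\rho$, every $T$ as above satisfies
\[
\big|\E_x(-1)^{G_{B,\rho}(x)+T(x)}\big|\le
\exp\left(-\frac{\gamma^2N}{32n_0}\right)+\theta^{1/4}\le2^{-k},
\]
where the last step uses $N/n_0\ge n_0^2\ge k^2$.
\end{proof}

\subsection{Composition (proof of Lemma~\ref{lem:compose})}

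\begin{lemcomp}[Restated]
If $F$ has $t$ variables and is $(d_1,\eta_1)$-hard, and $G$ is
$(d_2,\eta_2)$-hard, then $F\circ G$ is $(d_1d_2,\,\eta_1+t\eta_2)$-hard.
\end{lemcomp}

\begin{proof}
We analyze the simulation of Anshu et al.~\cite{AGJ17} by a hybrid argument. Let
$T$ have depth at most $d_1d_2$ and let $b=\lfloor d_2\rfloor$. We generate the
input to the $i$th copy of $G$, together with a bit $\xi_i$, while $T$ runs. The
first $b$ queries to the copy are answered by independent uniform bits. The bit
$\xi_i$ is drawn when the next query to the copy arrives or when $T$ halts,
whichever comes first. If the copy is \emph{real}, $\xi_i$ is drawn from the
distribution of $G$ conditioned on the answers given. If the copy is
\emph{ideal}, $\xi_i$ is uniform. In both cases the remaining variables are then
drawn uniformly subject to $G=\xi_i$, or set to zero if this is impossible.

If all copies are real, the input is uniform and $F(\xi)$ is the value of
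$F\circ G$, so $\E(-1)^{T+F(\xi)}$ is the correlation that we wish to bound. If
all copies are ideal, $\xi$ is uniform and may be drawn in advance. The output
of $T$ is then computed by a randomized tree that reads at most
$d_1d_2/(b+1)\le d_1$ bits of $\xi$, so $|\E(-1)^{T+F(\xi)}|\le\eta_1$.

It remains to bound the effect of changing one copy $i$ from real to ideal. Fix
the randomness used by all other copies. Until $\xi_i$ is drawn, $T$ acts on
copy $i$ as a tree of depth at most $b$, in the same way in both experiments.
Let $\mu$ be the mean of $(-1)^G$ on the leaf of this tree that is reached.
Labeling each leaf by the majority value of $G$ shows that $\E|\mu|\le\eta_2$.
Given the leaf, the two distributions of $\xi_i$ are at total variation distance
$|\mu|/2$, and after $\xi_i$ is drawn the two experiments follow the same rules.
The expectation of $(-1)^{T+F(\xi)}$ thus changes by at most $\eta_2$. Summing
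over the $t$ copies completes the proof.
\end{proof}

\end{document}
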